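\documentclass[11pt]{article}
\usepackage{amsfonts, amssymb, amsthm, amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{stuff}{\rm \hspace{-4pt}}[subsection]
\newcommand{\chow}{{\rm Chow}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{On the complexity of Chow varieties\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
\noindent Several finiteness theorems, among them the Iitaka-Severi theorem,
have been made effective by counting the irreducible components of a Chow
variety. For cycles of dimension $n$ and degree $d$ in a fixed projective
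space, the known estimate for this number is $\exp(O(d^{n+1}\log d))$.
We prove that the true exponent of $d$ is $1+n/2$, for every $n\geq 1$.
On any projective variety the number of components is at most
$\exp(O(d^{1+n/2}\log d))$, and in a projective space of dimension at least
$n+2$ it is at least $\exp(c\,d^{1+n/2})$ for large $d$.
\end{abstract}

\section*{Introduction}

Let $X\subset\PP^r$ be a complex algebraic subset. The effective cycles on
$X$ of dimension $n\geq1$ and degree $d$ are the points of the Chow variety
$\chow_{n,d}(X)$. The number $N_{n,d}(X)$ of its irreducible components is
the basic measure of its complexity. Bounds for such numbers were used by
Catanese \cite{Cat} for the moduli of surfaces of general type, and by Guerra
\cite{Gu}, Heier \cite{H}, and Guerra and Pirola \cite{GP} for the rational
maps from a fixed variety to varieties of general type.

For fixed $X$, the best general estimate we know of is
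$\log N_{n,d}(X)=O(d^{n+1}\log d)$, due to Koll\'ar \cite[I.3.28]{Kol}; see
also \cite{Gu}. It comes from B\'ezout's theorem, applied in a space which
parametrizes all the cycles. As the hypersurfaces of $\PP^{n+1}$ already
depend on about $d^{n+1}$ parameters, the exponent $n+1$ is the limit of that
method. In the opposite direction, Ellia, Hirschowitz and Mezzetti \cite{EHM}
proved that the number of families of smooth space curves has no polynomial
bound.

Here we determine the exponent in every dimension. We prove that, for
$r\geq n+2$ and $d$ large,
$$c\,d^{1+n/2}\ \leq\ \log N_{n,d}(\PP^r)\ \leq\ C\,d^{1+n/2}\log d,$$
with positive constants depending only on $r$ (theorems \ref{upper} and
\ref{lower}). The upper bound holds for every $X$, uniformly in terms of the
degree of its equations.

For the upper bound, we place a subvariety $Z$ as a divisor on a variety $W$
which depends on few parameters. It remains to describe the divisor class of
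$Z$ by equally few parameters, although $W$ may be very singular and the
class may have no representative of low degree. We record the Atiyah class of
$Z$ by means of a few rational functions, and recover the linear system $|Z|$
from them by integrating a differential equation (\S\ref{proofkey}). The idea
of controlling divisor classes in a family of curves by differential
equations goes back to Manin \cite{Ma}.

For the lower bound, we attach to a variety $\Lambda$ of codimension two some
hypersurfaces lying in hyperplanes, in such a way that the intersections
cannot be smoothed. This is the phenomenon familiar from a plane quartic with
a line attached, cf.\ \cite{HH2}. Linkage turns the configuration into an
irreducible cycle, and the intersections can be read from any deformation of
this cycle. They have codimension two in the hyperplanes, so the construction
can be repeated, and each step raises the exponent by $1/2$.

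Throughout, the constants implied by $O(\ )$ depend only on the dimension of
the ambient projective space.

\section{Results on projective varieties}
This section contains the known results that we need, with a few
consequences.

\subsection{Chow forms} \label{chowforms}
Let $R(\xi_0,\ldots,\xi_n)$ be homogeneous of degree $d$ in each of the
linear forms $\xi_i$ on $\PP^r$. Put $\xi=(\xi_1,\ldots,\xi_n)$, take one
more indeterminate linear form $\xi_0'$, and define
$$\chi(T)=R(\xi_0-T\xi_0',\xi),\qquad
p(T)=\frac{\partial R}{\partial \xi_0}(\xi_0-T\xi_0',\xi).$$
If $R$ is the Chow form $R_Z$ of a reduced cycle, then
$R=c(\xi)\prod\xi_0(p_j)$, where the $p_j$ are the points of $Z$ on $\xi=0$.
In this case $\chi$ has $d$ distinct roots $T_j$, and the vector $p(T_j)$
represents the point $p_j$.

\begin{lem} \label{equations}
Let $X\subset\PP^r$ be defined by equations of degree $\leq d'$. In the open
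set of forms $R$ for which $\chi$ has $d$ distinct roots, the Chow forms of
cycles on $X$ are defined by equations of degree $(d+d')^{O(1)}$.
\end{lem}

\begin{proof}
Let $Q(p)$ run through the equations of $X$, the forms $\xi_1,\ldots,\xi_n$,
and the coefficients of $R(s_0p,\ldots,s_np)$, where the $s_i$ are
indeterminate skew matrices. By the criterion of Chow and van der Waerden
\cite{CW} (see \cite[\S5.2]{GP}), $R$ is the Chow form of a cycle on $X$ if
and only if, for generic $\xi$, it is a product of linear factors
$\xi_0(p_j)$ with all $Q(p_j)=0$.

In our open set this is equivalent to the divisibility of every $Q(p(T))$ by
$\chi(T)$. Necessity is clear. Conversely, put $p_j=p(T_j)$. Then
$\xi'_0(p_j)=-\chi'(T_j)\neq0$, and $\xi_0(p_j)=T_j\xi_0'(p_j)$ by Euler's
identity, so these are $d$ distinct points. The conditions $Q(p_j)=0$ imply
that each of them gives a linear factor of $R(-,\xi)$. Finally, the
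divisibility is expressed by the vanishing of a pseudo-remainder, which has
the required degree.
\end{proof}

\subsection{Hilbert functions}
An irreducible variety is {\em partially defined in degree} $\sigma$ if it is
a component of the zero set of some forms of degree $\leq\sigma$. The first
statement below is due to Chardin and Philippon \cite[cor.~3]{CP}, and is
found in this form in \cite[thm.~2.5]{BS}. The second is Walsh's converse of
B\'ezout's inequality \cite[thm.~1.3]{Wa}.

\begin{thm} \label{hilbert}
Let $Y\subset\PP^r$ be irreducible, of dimension $m$ and degree $w$.
\begin{enumerate}
\item If $Y$ is partially defined in degree $\sigma$, and
$\mu=(r-m)(\sigma-1)$, then its Hilbert function in any degree $k>\mu$ is at
least $w\binom{k-\mu+m}{m}$.
\item $Y$ is a component of the zero set of $r-m$ forms, the product of whose
degrees is $O(w)$.
\end{enumerate}
\end{thm}

Degrees of Weil divisors on the normalization $\overline Y$ are taken with
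respect to the hyperplane class $H$.

\begin{cor} \label{ratio}
Assume that $m\geq1$ and that $Y$ is partially defined in degree $\sigma$.
\begin{enumerate}
\item If $\deg E\leq kw$, with $k\geq 0$, then
$h^0(\overline Y,E)\leq w\binom{k+m}{m}$.
\item The general curve section of $Y$ has geometric genus
$\gamma=O(w\sigma)$.
\item A rational function $\psi$ whose polar divisor on $\overline Y$ has
degree $\leq\kappa w$ is the quotient of two forms of degree
$O(\sigma+\kappa)$.
\end{enumerate}
\end{cor}

\begin{proof}
1. Restrict $E,E-H,\ldots,E-kH$ to a general hyperplane section, and use
induction. For $m=1$ each restriction contributes at most $w$.
2. Apply theorem \ref{hilbert}.1 to the curve: for $k$ large we get
$w(k-O(\sigma))\leq wk+1-\gamma$.
3. Let $V_k$ be the space of forms of degree $k$ on $Y$, and $E$ the polar
divisor. Both $V_k$ and $\psi V_k$ lie in $H^0(\overline Y,kH+E)$. They have
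nonzero intersection once
$2\binom{k-\mu+m}{m}>\binom{k+\kappa+m}{m}$, which happens for some
$k=O(\sigma+\kappa)$.
\end{proof}

\subsection{Irreducible sections}
We use the following case of a theorem of Benoist \cite[thm.~1.3]{Be}.

\begin{thm} \label{bertini}
Let $S\subset\PP^r$ be an integral surface. The cubics whose intersection
with $S$ fails to be an irreducible and generically reduced curve form a
closed set of codimension at least $2$.
\end{thm}

\subsection{Linkage} \label{linkage}
Let $Y\subset\PP^m$ be a reduced complete intersection of type $(k,k)$,
written as a union $A\cup A'$ without common components. Then
$\II_A/\II_Y\cong\omega_{A'}(m+1-2k)$. If $m=3$ one also has, see \cite{PS},
$$H^1(\II_A(j))\cong H^1(\II_{A'}(2k-4-j))^\vee,$$
$$p_a(A)-p_a(A')=(k-2)(\deg A-\deg A').$$

\begin{lem} \label{separate}
Some form of degree $2k-2$ vanishes on $A$ and on no component of $A'$.
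\end{lem}

\begin{proof}
The trace of a finite linear projection $A'\rightarrow\PP^{m-2}$ is a section
of $\omega_{A'}(m-1)$, nonzero on every component. It is thus a section of
$(\II_A/\II_Y)(2k-2)$. As $H^1(\II_Y(2k-2))=0$, it lifts to a form.
\end{proof}

\section{Elimination in small degree} \label{elimination}

We need to know that certain constructions are given by formulas of
polynomial degree. The point of view is that of parallel algebraic
computation, cf.\ \cite{BGH}.

\subsection{Computable vectors} \label{computable}
Fix a finite set $\ZZ$ and an integer $\delta\geq2$. Call a quantity
{\em small} if it is at most $\delta^{O(1)}$. Suppose that each $Z\in\ZZ$
comes with two vectors $a_Z,b_Z$ of small length, with entries in a field
containing $\CC$. We say that $b$ is {\em computable} from $a$ if $\ZZ$
splits into a small number of classes, on each of which the lengths are
constant and
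$$b_Z=\Phi(a_Z)/\Phi_0(a_Z),\qquad \Phi_0(a_Z)\neq0.$$
Here $\Phi_0$ and the entries of $\Phi$ are complex polynomials of small
degree, which depend only on the class. The index $Z$ will usually be
omitted.

A composition of $O(1)$ such steps is again of this kind. We may assume that
$O(1)$ small integers attached to $Z$ are constant. Nothing is required of
the coefficients of $\Phi$, so any object chosen in general position, once
for the whole of $\ZZ$, may be used freely. A polynomial which occurs as an
input or an output has small degree and $O(1)$ variables, and stands for the
vector of its coefficients.

{\em A basis of the kernel of a matrix of small size is computable from its
entries, and so is a solution of a solvable linear system.} Indeed, fix the
rank, and multiply on both sides by general constant matrices. The leading
minor of that order is then nonzero for every $Z$ in the class, and Cramer's
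rule applies.

It follows that exact quotients, greatest common divisors and squarefree
parts of polynomials are computable, since they are found by solving linear
systems once their degrees are fixed. Resultants are computable too.
Rational functions of small degree $\leq N$, with a common denominator, are
computable from their Taylor coefficients of order $\leq 2N$, again by one
linear system.

\begin{lem} \label{taylor}
Let $z(u)$ be a vector of power series at $u=u_0$, in $O(1)$ variables, such
that $\partial z/\partial u_i=\Phi_i(a,u,z)/\Phi_0(a,u,z)$ for all $i\geq1$,
with polynomials as above and $\Phi_0(a,u_0,z(u_0))\neq0$. Then the Taylor
coefficients of $z$ up to any small order are computable from
$a,u_0,z(u_0)$.
\end{lem}

\begin{proof}
By the chain rule, a derivative of order $j$ has the form
$\Psi(a,u,z)/\Phi_0^{2j}$, where $\deg\Psi=O(j\max_{i\geq0}\deg\Phi_i)$.
\end{proof}

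\subsection{Factors and intersections}

\begin{lem} \label{factor}
Up to scalar factors, the following hold.
\begin{enumerate}
\item An irreducible factor $G_1$ of a complex polynomial $G$ is computable
from $G$ and a general point of $G_1=0$.
\item Let $Y$ be irreducible of small degree. The space of forms of a given
small degree vanishing on $Y$ is computable from $R_Y$. If a form $P$ does
not vanish on $Y$, the Chow form of the intersection cycle $Y\cdot P$ is
computable from $R_Y$ and $P$.
\end{enumerate}
\end{lem}

\begin{proof}
1. We may take $G$ squarefree. Lemma \ref{taylor} applies to the implicit
function defined by $G=0$ at the given point. By B\'ezout's theorem in a
general plane through the point, a polynomial of degree $\deg G_1$ which
vanishes on this branch to order $>(\deg G)^2$ is proportional to $G_1$.
This is a linear problem.

2. Use the notation of \S\ref{chowforms} for $R_Y$. A form $P$ vanishes on
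$Y$ if and only if $\chi$ divides $P(p(T))$, a linear condition on $P$.
Otherwise, with $k=\deg P$, the product formula for resultants gives
$$R_{Y\cdot P}(\xi)=R_Y(\xi_0',\xi)^k\,
\prod_j\frac{P(p(T_j))}{\xi_0'(p(T_j))^k}.$$
The products over the roots of $\chi$ are resultants, up to powers of its
leading coefficient.
\end{proof}

\subsection{Conditions at the places of a curve} \label{places}
Let $K\supset\CC$ be a field, let $F\in K[x,y]$ be irreducible, of small
degree $w$, and monic of degree $w$ in $y$. Put $L=K(x)[y]/(F)$. An element
of $L$ is given by its {\em normal form}
$$\frac{1}{q(x)}\sum_{j<w}p_j(x)y^j,\qquad
q \mbox{ monic of least degree}.$$
The field operations and $\partial_x$ are computable on normal forms of small
degree. We recall Euler's lemma: if $\varphi$ is integral over $K[x]$, then
$F_y\varphi\in K[x,y]$. The same holds over a polynomial ring in several
variables, and also with the discriminant in place of $F_y$.

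Let $\Delta\in K[x]$ be squarefree. We normalize the places $v$ of $L/K$ over
$\Delta=0$ by $v(\Delta)=1$, so that their values are rational numbers of
denominator $\leq w$. The next lemma, a form of the indicial equation, allows
us to work on the normalization of the curve without constructing it.

\begin{lem} \label{valuations}
Let $\beta\in L$ be regular at the places $v$ over $\Delta=0$, with values
$\beta(v)\in v(L^*)\subset\mathbb Q$ of small absolute value. Given a small
number of elements $\varphi_j\in L$, the conditions
$$v\bigl(\textstyle\sum c_j\varphi_j\bigr)\geq\beta(v)
\quad\mbox{ for all } v \mbox{ over } \Delta=0$$
on the coefficients $c_j\in K$ are equivalent to a linear system computable
from $F,\Delta,\beta$ and the $\varphi_j$. The same holds for the places over
$x=\infty$.
\end{lem}

\begin{proof}
The derivation $\vartheta=(\Delta/\Delta_x)\,\partial_x$ satisfies
$\vartheta\varphi=v(\varphi)\varphi+{}$terms of higher valuation. So, for
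$\rho\in\mathbb Q$, the operator $\vartheta-\beta-\rho$ raises $v(\varphi)$
if $v(\varphi)=\beta(v)+\rho$, and preserves it otherwise.

Take a small integer $N$ larger than all $|\beta(v)|$ and than the degree of
the discriminant of $F$. Let $\Theta$ be the product of the commuting
operators $\vartheta-\beta-\rho$, over the rationals $0\leq\rho<3N$ of
denominator $\leq w$. If $v(\varphi)\geq\beta(v)$, then applying the factors
in increasing order gives $v(\Theta\varphi)\geq\beta(v)+3N>2N$. If
$v(\varphi)<\beta(v)$, then $v(\Theta\varphi)=v(\varphi)<N$.

By Euler's lemma, the required inequalities therefore hold if and only if the
coordinates of $\Delta^{-N}\Theta\varphi$ in the basis $1,y,\ldots,y^{w-1}$
are regular at the roots of $\Delta$. These coordinates are computable for
the $\varphi_j$, with a common denominator $h(x)$, because degrees grow
linearly when operators of first order with a fixed denominator are applied.
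The condition is that the numerators be divisible by
$\gcd(h,\Delta^{\deg h})$, and it is linear. At infinity use the coordinates
$1/x$, $y/x$.
\end{proof}

\section{The upper bound}

The first step is to cover the subvarieties of $X$ by few irreducible
families.

\subsection{The theorem}

\begin{thm} \label{upper}
Let $X\subset\PP^r$ be defined by equations of degree $\leq d'$, and let
$n,d,d'\geq1$. Then
$$N_{n,d}(X)\leq(d+d')^{\,C d^{1+n/2}},$$
where $C$ depends only on $r$.
\end{thm}

It is enough to count the components whose general cycle is reduced and
irreducible. Indeed, on an arbitrary component choose a cycle which lies on
no other, and write it as a sum of varieties, of degrees $d_i$. Each summand
lies on a component of the former kind, and the list of these determines the
given component. There are at most $2^d$ lists $(d_i)$, and
$\sum d_i^{1+n/2}\leq d^{1+n/2}$.

We may also replace $X$ by its image under the cubic Veronese embedding,
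which only changes $C$. Then $r\geq n+2$, and theorem \ref{bertini} applies
to the hyperplane sections of any surface in $X$.

On each component to be counted, choose a variety $Z$ which lies on no other
component. Let $\ZZ$ be the set of these varieties, put $\delta=d+d'$, and
use the language of \S\ref{elimination}.

\begin{prop} \label{key}
There is $e=O(d^{1+n/2})$ such that one can attach to each $Z\in\ZZ$ a vector
$t_Z\in\CC^e$ and a cycle $Z_\lambda$ on $X$ with the following properties.
The cycle is defined over $\CC(\lambda)$, where $\lambda$ is a vector of
indeterminates of small length; it specializes to $Z$; and its Chow form is
computable from $(t_Z,\lambda)$.
\end{prop}

The length of $\lambda$ may be of order $d^{n+1}$, but it does not enter the
count.

\begin{proof}[Proof of theorem {\rm\ref{upper}}]
On one class we have $R_{Z_\lambda}=\Phi(t_Z,\lambda)$, up to a scalar. Let
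$T\subset\CC^e$ be the set of those $t$ for which $\Phi(t,\lambda)$ is the
Chow form, over $\CC(\lambda)$, of a reduced cycle on $X$. It contains the
points $t_Z$ of the class. Apply lemma \ref{equations} and expand the
equations in monomials of $\lambda$. We see that $T$ is open in a subset of
$\CC^e$ defined by equations of small degree. By B\'ezout's inequality it has
at most $\delta^{O(e)}$ irreducible components.

For each component $T'$, the closure of the image of the rational map
$(t,\lambda)\mapsto\Phi(t,\lambda)$, $t\in T'$, is an irreducible subset of
$\chow_{n,d}(X)$. It contains $Z$ whenever $t_Z\in T'$. So this happens for
at most one $Z$ in the class. Since the number of classes is small,
$|\ZZ|\leq\delta^{O(e)}$.
\end{proof}

\begin{cor}
The smooth varieties of dimension $n$ and degree $d\geq2$, in all projective
spaces, fall into at most $d^{\,C d^{1+n/2}}$ deformation types, where $C$
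depends only on $n$.
\end{cor}

\begin{proof}
Embed them in $\PP^{2n+1}$ by general projection. If two of them lie on one
component of the Chow variety, they belong to a family over an irreducible
smooth curve. By Hironaka's lemma \cite[III.9.12]{Ha}, the family is smooth
over an open set containing both points.
\end{proof}

\subsection{Proof of proposition \ref{key}} \label{proofkey}

We build $t=t_Z$ by {\em recording} $O(1)$ blocks of $O(d^{1+n/2})$ complex
numbers. The word computable, used alone, means computable from what has been
recorded.

\begin{stuff} \em \label{stepW}
A variety containing $Z$ as a divisor.
Put $c=r-n\geq2$. By theorem \ref{hilbert}.2, $Z$ is a component of the zero
set of forms $f_1,\ldots,f_c$, of degrees $\sigma_1\leq\cdots\leq\sigma_c$
with $\prod\sigma_i=O(d)$. Choose a chain
$\PP^r=W_0\supset W_1\supset\cdots\supset W_c=Z$, where $W_i$ is a component
of $W_{i-1}\cap\{f_i=0\}$. By Krull's theorem, $W_i$ has codimension $i$ and
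is a component of $f_1=\cdots=f_i=0$. Put $W=W_{c-1}$, $w=\deg W$ and
$\sigma=\sigma_{c-1}$. Then $W$ has dimension $n+1$, is partially defined in
degree $\sigma$, and
\begin{equation} \label{budget}
w\sigma=O(d),\qquad \sigma^2=O(d),\qquad w\sigma^{n+1}=O(d^{1+n/2}).
\end{equation}

For $i<c$, the forms of degree $\sigma_i$ on $W_{i-1}$ make a space of
dimension
$$O(\sigma_1\cdots\sigma_{i-1}\sigma_i^{\,r-i+1})=O(d\sigma_i^n)
=O(d^{1+n/2}),$$
by corollary \ref{ratio}.1. A general space of forms on $\PP^r$, of dimension
$O(d^{1+n/2})$ and chosen once for all $Z$ with the given $\sigma_i$, maps
onto it. We record the coordinates of an element of this space which agrees
with $f_i$ on $W_{i-1}$. We also record a general zero of $R_{W_i}$. By lemma
\ref{factor} and induction, $R_W$ is computable.

By the same lemma, {\em if $Z$ is a component of $W\cdot G$ for a computable
form $G$, then the proposition holds for $Z$}, with $Z_\lambda=Z$. Taking for
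$G$ a general equation of $X$, we may thus assume $W\subset X$.

Choose general affine coordinates in $\PP^r$, the same for all $Z$, and call
the first $n+2$ of them $u_1,\ldots,u_n,x,y$. Let $F(u,x,y)$ be the equation
of the birational image of $W$ in these coordinates, monic in $y$. Let
$\Delta(u,x)$ be the squarefree part of its discriminant in $y$; we can take
it monic in $x$. These are computable, and so are the expressions of the
other coordinates on $W$ as polynomials in $u,x,y$ divided by $F_y$. Taking
$G=F_y$ above, we may assume that $F_y$ does not vanish on $Z$. We can then
regard $Z$ as a prime divisor on the normalization $\overline W$, birational
to its image.
\end{stuff}

\begin{stuff} \em \label{stepD}
Reduction of the divisor class.
Put $K=\CC(u)$ and $L=\CC(W)$. Then $L/K$ is as in \S\ref{places}, and has
genus $\gamma=O(w\sigma)$. Its finite places are the prime divisors of
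$\overline W$ which dominate the $u$-space, and $Z$ is one of them, of degree
$d$. Over $x=\infty$ there are $w$ places, rational over $K$, at which $y/x$
takes distinct complex values. Their centres are the base points of
$u:W\dasharrow\PP^n$, which are smooth points of $W$. Let $H_\infty$ be the
divisor at infinity on $\overline W$; it is prime.

{\em Every prime divisor other than $H_\infty$ and the finite places is the
zero divisor of a polynomial in $u$.} Indeed, as the fibres of $u$ are
curves, it dominates an irreducible hypersurface $g(u)=0$. The fibres over a
general line form a general pencil on a general surface section of $W$. By
theorem \ref{bertini} they are all irreducible and generically reduced; in
particular $W$ is smooth at their general points. So this holds over a
general point of $g=0$, and the zero divisor of $g$ is prime.

On the curve $L/K$, take a chain $0=N_0<N_1<\cdots$ of divisors at infinity,
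with $\deg N_j=j$. Let $j$ be the first index such that $H^0(N_j-Z)\neq0$.
Then $j\leq d+\gamma$, and the space is generated over $K$ by one function
$\varphi$. Let $D$ be the finite part of $\dv\varphi-Z$. On the curve $L/K$
we have
\begin{equation} \label{rigid}
D\geq0,\qquad \deg D\leq\gamma,\qquad H^0(D)=K.
\end{equation}

The divisor $D$ has small degree on $\overline W$ as well. To see this, write
$\varphi=P/F_y$ with $P\in K[x,y]$ of degree $<j+w$. The conditions on
$\varphi$ over $\Delta=0$ and at infinity are given by lemma
\ref{valuations}, where $\beta$ is respectively $0$ and an interpolating
polynomial in $y/x$. Vanishing on $Z$ means that $P(x,G_1/G_x)\equiv0$ modulo
$G$, where $G(u,x)=0$ is the projection of $Z$, on which $y=G_1/G_x$ with
$\deg G_1\leq d$. All these are linear conditions whose coefficients have
small degree in $u$. By Cramer's rule we can choose $P$ of small degree in
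$u$, which proves the assertion.

Multiplying $\varphi$ by an element of $K$, we now obtain on $\overline W$
\begin{equation} \label{class}
\dv\varphi=Z+D-kH_\infty,\qquad k \mbox{ small}.
\end{equation}
\end{stuff}

\begin{stuff} \em \label{stepconn}
Two connections.
Let $\widetilde W\rightarrow\overline W$ be a resolution which is an
isomorphism over the smooth locus. We write $\zeta$ for a local equation of
the strict transform of $Z$. Let $M$ be nef and big on $\widetilde W$, with
sections $a_0,\ldots,a_{n+1}$ such that the functions $x_i=a_i/a_0$ are
algebraically independent. Put $M_0=\dv a_0$. The form
$dx_1\wedge\cdots\wedge dx_{n+1}$ has divisor $B-(n+2)M_0$ with $B\geq0$, and
a product of $n$ of the $dx_i$ has poles at most $(n+1)M_0$. Hence
$$\Omega^1_{\widetilde W}\ \subset\
\mathcal G:=\bigoplus_i\OO(B-M_0)\,dx_i\ \subset\
\Omega^1_{\widetilde W}(B+M_0).$$
As $B-M_0\sim K_{\widetilde W}+(n+1)M$, the Kawamata-Viehweg theorem gives
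$H^1(\mathcal G)=0$. So the Atiyah class of $Z$, represented by the
logarithmic differentials of the transition functions, vanishes in
$H^1(\mathcal G)$. This means that some rational $1$-form is everywhere
locally congruent to $d\log\zeta$ modulo $\mathcal G$.

We use this twice. First take $M=H$ and the functions $u,x$. Call the
resulting form $\theta'$, and the ramification divisor $B'$.

Next take for $M$ the moving part of $|K_{\widetilde W}+(n+3)H|$. This system
generates $1$-jets at the smooth points of $\overline W$. Indeed, let $\pi$
be the map to $\PP^{n+1}$ given by $u,x$, which is finite on $\overline W$,
and let $\mathcal E=\pi_*\omega_{\widetilde W}$. By the
Grauert-Riemenschneider and Kawamata-Viehweg theorems, $\mathcal E(n+2)$ is
$0$-regular. So $\mathcal E(n+3)$ generates $1$-jets on $\PP^{n+1}$, and the
assertion follows. After further blowing up over the singular locus we may
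assume that $M$ is free, and it is big. With general sections $a_i$ we get a
form $\theta''$ and divisors $B'',M_0''$. These divisors avoid the base
points of $u$, and contain no prime divisor of $\overline W$ over $\Delta=0$.
At these points, and generically along these prime divisors,
$\theta''-d\log\zeta$ is therefore regular.

Define
$$\theta=d\log\varphi-\theta',\qquad \alpha=\theta''-\theta'.$$
Write $\theta=\theta_x\,dx+\sum\theta_i\,du_i$, and similarly for $\alpha$.
With $\partial_i=\partial/\partial u_i$, put
\begin{equation} \label{curvature}
\eta_i=\partial_i\theta_x-\partial_x\theta_i .
\end{equation}
The logarithmic terms cancel in $\alpha$ and in $d\theta$. By the inclusions
above, the coefficients of a regular $1$-form in the basis $du_i,dx$ have
poles at most $B'$. So the coefficients of $\alpha$ have poles at most
$B'+B''+M_0''$, and the $\eta_i$ have poles at most $3B'$. All these divisors
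have degree $O(w\sigma)$, since $K_{\widetilde W}\cdot H^n\leq2\gamma$.

By corollary \ref{ratio}.3, each of $\alpha_x,\alpha_i,\eta_i$ is a quotient
of two forms of degree $O(\sigma)$. On $W$ such forms depend on
$O(w\sigma^{n+1})$ parameters. By (\ref{budget}) we may record them, in the
manner of \ref{stepW}.

We also note the local shape of $\theta$, and the orders of $D$ in terms of
it. At a finite place $v$ which is not over $\Delta=0$, the form
$\theta-d\log(\varphi/\zeta)$ is regular. Hence:
\begin{itemize}
\item[(i)] at such a place $\theta_x$ and $\theta_i$ are regular if
$v\notin D$; if $v\in D$ they have at most simple poles, and the residue of
$\theta_x\,dx$ is the multiplicity of $v$ in $D$.
\end{itemize}
At the other places $\theta-\alpha-d\log(\varphi/\zeta)$ is regular. So
$\theta-\alpha$ has regular coefficients in the logarithmic basis, which is
$du_i,\,d\Delta/\Delta$ over $\Delta=0$ and $du_i,\,dx/x$ at infinity. Hence:
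\begin{itemize}
\item[(ii)] $\theta_i-\alpha_i-(\theta_x-\alpha_x)\,\partial_i\Delta/\Delta_x$
is regular over $\Delta=0$, and $\theta_i-\alpha_i$ is regular at infinity;
\item[(iii)] $(\theta_x-\alpha_x)\Delta/\Delta_x$ is regular at each $v$ over
$\Delta=0$, and its value is $v(\varphi/\zeta)$, the valuation of a local
equation of $D$.
\end{itemize}
\end{stuff}

\begin{stuff} \em \label{stepode}
The differential equation.
By (\ref{class}), the functions $\theta_x,\theta_i$ have polar divisors of
small degree on $\overline W$. So they are quotients of forms of small
degree. Let $\sum p_jy^j/q$ be the normal form of $\theta_x$ over $K$, and
let $z=z(u)$ be the vector of its coefficients. It has small length, and its
entries are rational functions of small degree with a common denominator of
small degree.
\medskip

{\bf Claim:} the vectors $\partial_iz$ are computable from $(t,u,z)$, all
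entries being regarded as elements of $K$.
\medskip

Consider the functions $\psi=a\theta_x+b/\Delta^N$, where $N$ is small and
$a,b\in K[x,y]$ have small degree. The function $\theta_i$ is of this form.
Indeed, by (i) and interpolation, there is $a$ of degree $\leq\gamma$ such
that $\theta_i-a\theta_x$ has poles only over $\Delta=0$ and at infinity.
These poles have small order, and Euler's lemma provides $b$.

Impose on $\psi$ the conditions (ii) which hold for $\theta_i$. By lemma
\ref{valuations}, this is a solvable linear system for $(a,b)$, computable
from $(t,u,z)$. For any solution, $\psi-\theta_i$ is regular over $\Delta=0$
and at infinity, and elsewhere it has at most simple poles, lying in $D$. By
(\ref{rigid}) it belongs to $K$. Thus (\ref{curvature}) yields
$$\partial_i\theta_x=\partial_x\psi+\eta_i .$$

Now apply $\partial_i$ to $q\theta_x=\sum p_jy^j$, using
$\partial_iy=-F_{u_i}/F_y$. We get a linear system for the polynomials
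$\partial_ip_j$ and $\partial_iq$, with $\deg\partial_iq<\deg q$. It has only
one solution, because a difference of solutions satisfies
$\dot q\,\theta_x=\sum\dot p_jy^j$, and the degree of $q$ is minimal. The
claim is proved.
\medskip

It remains to record an initial value. On the curve $L/K$ the polar divisor
of $\theta_x$ is at most $D+B'$, since locally $\theta$ is congruent to
$d\log(\varphi/\zeta)$ modulo the first sheaf $\mathcal G$. So it has degree
$O(w\sigma)$. Choose a general point $u_0$, the same for all $Z$. Then the
denominators in the claim do not vanish at $u_0$, and $z(u_0)$ gives the
normal form of the restriction of $\theta_x$ to the curve $u=u_0$. By
corollary \ref{ratio} for this curve, the restriction is a quotient of forms
of degree $O(\sigma)$, which depend on $O(w\sigma)$ parameters. We record
them.

Now $z(u_0)$ is computable. By lemma \ref{taylor}, so are the Taylor
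coefficients of $z$ up to any small order. Hence the rational functions
$z(u)$ are computable, that is, {\em $\theta_x$ is computable}.
\end{stuff}

\begin{stuff} \em
The linear system.
By (\ref{class}), $Z$ is a member of the system defined by
$V=H^0(\overline W,kH_\infty-D)$. By the homogeneous form of Euler's lemma,
every element of $V$ can be written $P/F_y$, where $P\in\CC[u,x,y]$ has
degree $\leq k+w-1$, and degree $<w$ in $y$. Conversely, the only poles of
such a function are over $\Delta=0$, and along $H_\infty$ with order
$\leq k$. So it lies in $V$ if and only if its divisor is $\geq D$ at the
finite places.

Let $\Delta'\in K[x]$ be the product of the irreducible factors of $q$ which
do not divide $\Delta$. By (i), only the places over $\Delta\Delta'=0$
matter. By (iii) and (i), the conditions there are those of lemma
\ref{valuations}, with
$$\beta=(\theta_x-\alpha_x)\Delta/\Delta_x \ \mbox{ for } \Delta,\qquad
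\beta=\theta_x\Delta'/\Delta'_x \ \mbox{ for } \Delta'.$$
They form a linear system computable from $(t,u)$. Clear the denominators and
expand in monomials of $u$. This gives a computable system over $\CC$ for the
coefficients of $P$, hence a computable basis $P_j/F_y$ of $V$. We regard the
$P_j$ as forms of degree $k+w-1$.

If $\dim V=1$, then $Z$ is a component of $W\cdot P_1$, and we are done by
\ref{stepW}. Otherwise $|Z|$ has no fixed part, because $Z$ is prime. Put
$P_\lambda=\sum\lambda_jP_j$. Then
$$W\cdot P_\lambda=Z_\lambda+E,$$
where $Z_\lambda$ is the direct image on $W\subset X$ of the generic member
of $|Z|$, and $E$ is that of $D$ plus the zero divisor of $F_y$. No component
of $Z_\lambda$ is defined over $\CC$, so $R_E$ is the greatest common divisor
of $R_{W\cdot P_\lambda}$ and $R_{W\cdot P_1}$. By lemma \ref{factor}.2, the
form $R_{Z_\lambda}=R_{W\cdot P_\lambda}/R_E$ is computable from
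$(t,\lambda)$. As $Z_\lambda$ specializes to $Z$, the proposition is proved.
\qed
\end{stuff}

\section{The lower bound}

The second step is to construct many cycles, no two of which belong to one
irreducible family.

\begin{thm} \label{lower}
For every $n\geq1$ there are $c>0$ and $d_0$ such that
$$N_{n,d}(\PP^r)\geq\exp(c\,d^{1+n/2})
\quad\mbox{ for all } r\geq n+2,\ d\geq d_0.$$
\end{thm}

We work in codimension two in $\PP^m$, $m\geq3$. A superscript $0$ denotes
the section by a general $\PP^3$. A {\em deformation} of a cycle $Z$ is a map
from a smooth pointed curve to the Chow variety, sending the marked point to
$Z$. Finite base changes are allowed, and $Z_\eta$ denotes the geometric
generic cycle. The $\PP^3$ is taken over $\CC$, general for $Z_\eta$ too.

A reduced subset of codimension two is called {\em $\rho$-defined} if the
forms of degree $\rho$ vanishing on it cut out its general plane section as a
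scheme.

\subsection{Linkage and deformations}
In the Chow variety the components of a reducible cycle move independently.
After linkage, the sectional genus of their union is preserved.

\begin{prop} \label{link}
Let $\Gamma\subset\PP^m$ be reduced of codimension two. Assume that
$\Gamma^0$ is nodal, and that its ideal sheaf is generated by the forms of
degree $\rho$ vanishing on $\Gamma$. Let $Z$ be the residual of $\Gamma$ in
the intersection of two general hypersurfaces of degree $k=2\rho+1$
containing $\Gamma$.
\begin{enumerate}
\item $Z$ is irreducible and $(2k-2)$-defined, and $Z^0$ is smooth.
\item In every deformation, $Z_\eta$ lies on exactly a pencil of
hypersurfaces of degree $k$. The residual cycle $\Gamma_\eta$ specializes to
$\Gamma$, and the flat limit of $\Gamma_\eta^0$ is $\Gamma^0$.
\end{enumerate}
\end{prop}

\begin{proof}
The blow-up of $\PP^3$ along $\Gamma^0$ has finitely many singular points,
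and our forms of degree $k$ give a free system on it, of degree $1$ on the
exceptional fibres. Two general members meet in a smooth curve which contains
no such fibre. So this curve is embedded in $\PP^3$, and $Z^0$ is smooth.

The curve $\Gamma^0$ also lies in a complete intersection of type
$(\rho,\rho)$ with reduced, possibly empty, residual. By \S\ref{linkage} it
follows that $H^1(\II_{\Gamma^0}(j))=H^1(\OO_{\Gamma^0}(j))=0$ for
$j>2\rho-4$, that is for $j\geq k-4$. Applying \S\ref{linkage} again, we get
\begin{equation} \label{vanishing}
H^1(\II_{Z^0}(j))=0 \ \mbox{ for } j\leq k,\qquad
h^0(\II_{Z^0}(k-1))=0,\qquad h^0(\II_{Z^0}(k))=2.
\end{equation}
In particular $Z^0$ is connected. Together with lemma \ref{separate}, this
proves 1.

By Hironaka's lemma the flat limit of $Z_\eta^0$ is the smooth curve $Z^0$.
So (\ref{vanishing}) holds for $Z^0_\eta$, by semicontinuity and base change.
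For a variety $Y$ of dimension $\geq2$ and a general hyperplane $H$, consider
$$0\rightarrow\II_Y(j-1)\rightarrow\II_Y(j)\rightarrow
\II_{Y\cap H,H}(j)\rightarrow0.$$
Since $H^1(\II_Y(j))=0$ for $j<0$, induction on $j$ shows that
(\ref{vanishing}) passes from $Y\cap H$ to $Y$. Hence it holds for $Z_\eta$.

The limit of the pencil through $Z_\eta$ is the unique pencil through $Z$.
Therefore $Z_\eta+\Gamma_\eta$ is a reduced complete intersection which
specializes to $Z+\Gamma$. By the genus formula of \S\ref{linkage},
$\Gamma^0_\eta$ and $\Gamma^0$ have the same Hilbert polynomial. The flat
limit of the first contains the second, so they are equal.
\end{proof}

\subsection{Nodes which cannot be smoothed}

\begin{lem} \label{nodes}
Let $D$ be a component of a nodal curve in $\PP^3$, and let $A$ be the set of
nodes lying on $D$. Assume that $D$ is a smooth plane curve of degree
$b\geq4$, that the other branches at $A$ are transversal to its plane, and
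that $A$ imposes independent conditions on curves of degree $b-4$. Then in a
flat deformation over $\CC[[t]]$ no node of $A$ is smoothed, and $D$ deforms
to a plane component of the generic fibre.
\end{lem}

\begin{proof}
At $p\in A$ the total space has a formal equation $xy=t^{c_p}$, where $x$ is
a coordinate on $D$, and $c_p=\infty$ if the node is not smoothed. Let $c$ be
the least $c_p$, with $c=\infty$ if $A$ is empty.

Let $h$ be a linear form over $\CC[[t]]$ which reduces to the equation of the
plane. Suppose that on the total space it is divisible by $t^\mu$ along
$D-A$, where $1\leq\mu\leq c$. This is always true for $\mu=1$. Then
$g=(h/t^\mu)|_{D-A}$ is a rational section of $\OO_D(1)$. At $p$ we have
$$h=\sum_{i\geq0}a_ix^i+\sum_{i\geq1}b_iy^i
=\sum_{i\geq0}a_ix^i+\sum_{i\geq1}b_i\,t^{ic_p}x^{-i},$$
with $a_i,b_i\in\CC[[t]]$, and $b_1$ is a unit by transversality. So $g$ is
regular at $p$ if $\mu<c_p$, and has a simple pole if $\mu=c_p$.

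If $\mu<c$, then $g$ is a linear form, and $h-t^\mu g$ is divisible by
$t^{\mu+1}$. If $c$ were finite we would reach $\mu=c$, and obtain a section
of $\OO_D(1)(A)$ with a pole. But $K_D=\OO_D(b-3)$, so Riemann-Roch and the
assumption on $A$ give $h^0(\OO_D(1)(A))=h^0(\OO_D(1))$. Thus $c=\infty$.
Separating the two sheets at each $p$, we see that $D$ is the special fibre
of a component of the total space. The limit of the successive forms $h$
vanishes on this component.
\end{proof}

\subsection{Configurations} \label{config}
Fix $s$ general hyperplanes $H_j=\{h_j=0\}$ in $\PP^m$. A {\em configuration
of degree} $\rho$ consists of a reduced $\Lambda$ of codimension two and, for
each $j$, a union $A_j$ of components of $\Lambda\cap H_j$, such that:
\begin{itemize}
\item[(a)] $\Lambda^0$ is smooth, transversal to each $H_j$ and disjoint from
each $H_i\cap H_j$, and its ideal sheaf is generated by the forms of degree
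$\rho$ vanishing on $\Lambda$;
\item[(b)] $A_j$ is $\rho$-defined in $H_j$, and $A_j^0$ imposes independent
conditions on forms of degree $\rho$;
\item[(c)] some form $v_j$ of degree $\rho$ on $H_j$ vanishes on the
remaining components of $\Lambda\cap H_j$, and on no component of $A_j$;
\item[(d)] every form of degree $\geq\rho$ on $H_j$ which vanishes on
$\Lambda\cap H_j$ extends to a form vanishing on $\Lambda$.
\end{itemize}
Let $g_j$ be a general form of degree $b=\rho+4$ vanishing on $A_j$. Put
$$D_j=\{h_j=g_j=0\},\qquad \Gamma=\Lambda+D_1+\cdots+D_s.$$
By (a), (b) and Bertini's theorem, the curves $D_j^0$ are smooth and pairwise
disjoint, and $D_j^0\cap\Lambda^0=A_j^0$. So $\Gamma^0$ is nodal, and lemma
\ref{nodes} applies to every $D_j^0$.

\begin{lem} \label{generate}
The ideal sheaf of $\Gamma^0$ is generated by the forms of degree $\rho+s+3b$
vanishing on $\Gamma$.
\end{lem}

\begin{proof}
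A point of $\PP^3$ lies on at most three $H_j$. So $\prod\II_{D_j^0}$ is
generated by the products obtained from $h_1\cdots h_s$ on replacing at most
three factors $h_j$ by $g_j$. Multiplying these by the equations of
$\Lambda$, we generate $\II_{\Lambda^0}\prod\II_{D_j^0}$, which is
$\II_{\Gamma^0}$ away from the nodes.

By (c) and (d), $v_jg_j$ extends from $H_j$ to a form $G_j$ vanishing on
$\Lambda$. Then $G_j\prod_{i\neq j}h_i$ vanishes on $\Gamma$, and defines in
$\PP^3$ a surface which is smooth at $A_j^0$. On this surface, near $A_j^0$,
the ideal of $\Gamma^0$ is the product of the ideals of its two branches.
\end{proof}

Proposition \ref{link} now attaches to the configuration an irreducible
variety $Z$. If $\rho=O(s)$, then $Z$ is $O(s)$-defined and has degree
$O(s^2)$. Its degree, and the degree $k$ of the link, depend only on $\rho$,
$s$ and $\deg\Lambda$.

\begin{prop} \label{persist}
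In every deformation of $Z$ we have
$\Gamma_\eta=\Lambda_\eta+\sum D_{j,\eta}$, where $\Lambda_\eta$ specializes
to $\Lambda$, and $D_{j,\eta}$ lies in a hyperplane and specializes to $D_j$.
The union $A_{j,\eta}$ of the components of codimension three of
$D_{j,\eta}\cap\Lambda_\eta$ specializes to $A_j$, as a cycle.
\end{prop}

\begin{proof}
For the sections by $\PP^3$, this follows from proposition \ref{link} and
lemma \ref{nodes}. The components of $\Gamma_\eta$ correspond to those of
$\Gamma_\eta^0$, and a variety lies in a hyperplane if its general curve
section does. Finally, the limit of $A_{j,\eta}$ is supported in
$D_j\cap\Lambda$ and its section is the reduced cycle $A_j^0$, so it is
$A_j$.
\end{proof}

\subsection{Proof of theorem \ref{lower}}
We prove by induction on $m\geq3$ the following statement.
\medskip

{\em There is $c_m>0$ such that, for every large $s$, there is a set $\ZZ_m$
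of at least $\exp(c_ms^m)$ irreducible varieties of codimension two in
$\PP^m$, no two on the same component of the Chow variety. They are
$O(s)$-defined, have smooth curve sections, and have a common degree
$O(s^2)$.}
\medskip

The members will come from configurations with fixed $\rho$ and
$\deg\Lambda$, in which every component of $\Lambda$ is either linear or
nondegenerate. Suppose that two of the resulting varieties lie on one
component, and join them by an irreducible curve. The generic cycle $Z_\eta$
of this curve determines $\Gamma_\eta$. The $D_{j,\eta}$ are exactly the
nonlinear components of $\Gamma_\eta$ which lie in a hyperplane. So
proposition \ref{persist} shows that, {\em up to a permutation of the indices
$j$, the two configurations are specializations of the same data
$(\Lambda_\eta,D_{j,\eta},A_{j,\eta})$.}

\begin{stuff} \em
The case $m=3$.
Let $\Lambda$ be a union of $s^2$ general lines. By the theorem of Hartshorne
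and Hirschowitz \cite{HH1}, the restriction of forms of any degree to
$\Lambda$ has maximal rank. So it is surjective in degree $3s-1$, and
$\II_\Lambda$ is $3s$-regular. The same is then true of the ideal of every
subset of $\Lambda\cap H_j$ in $H_j$. Hence arbitrary subsets
$A_j\subset\Lambda\cap H_j$ give a configuration of degree $3s$.

The choice of these subsets amounts to an $s\times s^2$ matrix of zeros and
ones, which tells which lines meet which $D_j$. The lines are disjoint, so
$\Lambda_\eta$ consists of $s^2$ lines too, and it has the same incidence
matrix with the $D_{j,\eta}$. Thus two matrices can give varieties on the
same component only if they differ by permutations of rows and columns. We
obtain
$$|\ZZ_3|\geq\frac{2^{s^3}}{s!\,(s^2)!}\geq\exp(c_3s^3).$$
\end{stuff}

\begin{stuff} \em
The inductive step.
Choose any $s$ members of $\ZZ_{m-1}$, repetitions being allowed. They are
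$\rho_0$-defined, with $\rho_0=O(s)$. Place them in the hyperplanes by
general projectivities, obtaining $A_j\subset H_j$. Form products as in the
proof of lemma \ref{generate}, with the equations of $A_j$ in place of $g_j$.
This shows that the forms of degree $\rho_1=s+3\rho_0$ vanishing on
$\bigcup A_j$ cut out the finite set $\bigcup A_j^0$ as a scheme in $\PP^3$.

Let $\Lambda$ be the intersection of two general such forms, and put
$\rho=2\rho_1$. Condition (a) holds by Bertini's theorem; at the base points,
note that the two differentials are general. So $\Lambda\cap H_j$ is a
reduced complete intersection, which gives (d), and $A_j$ is one of its
components. Lemma \ref{separate} in $H_j$ gives (c). The same lemma in the
plane $H_j^0$, applied to each point, gives the independence required in (b).

Suppose that two choices lead to varieties on the same component. After a
permutation, the corresponding $A_j\subset H_j$ and $A_j'\subset H_j'$ are
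specializations of one cycle $A_{j,\eta}$. Project from a general point to
$\PP^{m-1}$. We find that projective copies of the two chosen members of
$\ZZ_{m-1}$ lie on one component of the Chow variety. The projective group is
connected, so it preserves each component, and the two members coincide.
Hence the two choices agree up to order, and
$$|\ZZ_m|\geq|\ZZ_{m-1}|^s/s!\geq\exp(c_ms^m).$$
\end{stuff}

\begin{stuff} \em
Conclusion.
Take $m=n+2$ and $s=\lfloor\epsilon\sqrt d\rfloor$, with $\epsilon>0$ such
that the members of $\ZZ_m$ have degree $\leq d$. Add general linear spaces
of dimension $n$ to each member $Z$, so as to reach degree $d$. The curve
section is the disjoint union of $Z^0$ and some lines. An irreducible curve
has a connected limit, so every deformation of the new cycle consists of a
deformation of $Z$ and of linear spaces. Hence no two of the new cycles lie
on one component of $\chow_{n,d}(\PP^m)$.

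The same is true in $\PP^r\supset\PP^m$, because a curve joining two of them
could be projected to $\PP^m$ from a general centre. Therefore
$N_{n,d}(\PP^r)\geq\exp(c_ms^{n+2})$, as required. \qed
\end{stuff}

\begin{rem} \em
We do not know whether the factor $\log d$ between the two bounds is
necessary. Also, theorem \ref{lower} concerns the whole Chow variety. It
shows that a count of all the components cannot give an exponent better than
$1+n/2$, but it gives no lower bound for the number of rational maps in the
Iitaka-Severi theorem, whose graphs lie on special components.
\end{rem}

\end{document}
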